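\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ci}{\mathbb{C}_\infty}
\newcommand{\bfg}{\mathbf{G}}
\newcommand{\bfp}{\mathbf{P}}
\newcommand{\bfu}{\mathbf{U}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\mco}{\mathcal{O}}
\newcommand{\mct}{\mathcal{T}}
\newcommand{\mch}{\mathcal{H}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Har}{Har}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rank}{rank}
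\DeclareMathOperator{\dist}{dist}

\title[Integral duality]{Integral duality over function fields, and Drinfeld cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a noncocompact $S$-arithmetic subgroup of a simply connected simple group over a global function field of characteristic $p$, and suppose that $\Gamma$ has only $p$-torsion. We prove that $\Gamma$ satisfies Borel-Serre duality over $\Z$, in every degree and for every coefficient module, once the orientation module is replaced by the Steinberg module of the Euclidean building. We use this to identify Drinfeld cusp forms of arbitrary rank with harmonic cocycles, extending Teitelbaum's theorem in rank two, and we obtain a formula for their dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Arithmetic groups}
Fix a global field $K$ and a finite nonempty set $S$ of places of $K$ that contains the archimedean ones. Let $\bfg$ be a simply connected, absolutely almost simple $K$-group of $K$-rank $r\geq 1$, and let $\Gamma\leq\bfg(K)$ be commensurable with $\bfg(\mco_S)$. Then $\Gamma$ acts properly, with finite covolume, on the product $X=\prod_{v\in S}X_v$ of the symmetric spaces and Euclidean buildings of the groups $\bfg(K_v)$. We write $d=\dim X$.

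There are two Steinberg modules in this situation. If $\mct$ is the Tits building of $\bfg$ over $K$, they are
$$\St_K=\widetilde H_{r-1}(\mct;\Z)\qquad\text{and}\qquad \St_S=H^d_c(X;\Z).$$
When $K$ is a number field and $\Gamma$ is torsion-free, Borel-Serre \cite{BS1,BS2} proved that $\Gamma$ is a duality group of dimension $d-r$ with dualizing module $\St_K\otimes\St_S$. If every place in $S$ is archimedean, then $\St_S$ is the orientation module of $X$, and their theorem says that
\begin{equation}\label{e:bs}
H^i(\Gamma;\Hom(\St_S,M))\cong H_{d-r-i}(\Gamma;\St_K\otimes M)
\end{equation}
for every $\Gamma$-module $M$.

\subsection{Function field case}
From now on $K$ is a function field of characteristic $p$, so that $d=\sum_{v\in S}\rank_{K_v}\bfg$. We say that $\Gamma$ \emph{has only $p$-torsion} if all of its finite subgroups are $p$-groups. This can be arranged by passing to a congruence subgroup, but the $p$-torsion cannot be removed. The group $\Gamma$ has infinite cohomological dimension and is not of type $FP_d$ (see \cite{BKW}), so it is far from being a duality group.

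Following a suggestion of Prasad, Studenmund-Wortman \cite{SW} looked for the analogue of Borel-Serre in this setting. Their proposal is that $\Gamma$ is a \emph{semiduality group} over $\Z[1/p]$. This gives maps from homology to cohomology that are isomorphisms under finiteness hypotheses on the coefficients. They proved it when $X$ is a product of trees, with an uncountable dualizing module, and they conjectured it in general.

Inverting $p$ discards much of what is special to function fields. For example, it is with coefficients in characteristic $p$ that $H^d$ can be infinite dimensional \cite{W}, and that $\Gamma$ is related to Drinfeld modular forms. In this paper we keep the prime $p$ and look for an exact duality. We neither use nor prove the conjecture of \cite{SW}, which concerns different cohomology groups.

\subsection{Main result}
We show that \eqref{e:bs} holds over function fields exactly as it is written, and that it is symmetric in the two Steinberg modules.

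\begin{theorem}\label{t:main}
Suppose that $\Gamma$ has only $p$-torsion. Then $\St_K$ and $\St_S$ are $\Z\Gamma$-modules of type $FP$, and each has projective dimension $d-r$. For every $\Gamma$-module $M$ and every $i\in\Z$ there are natural isomorphisms
\begin{align*}
H^i(\Gamma;\Hom(\St_S,M))&\cong H_{d-r-i}(\Gamma;\St_K\otimes M),\\
H^i(\Gamma;\Hom(\St_K,M))&\cong H_{d-r-i}(\Gamma;\St_S\otimes M).
\end{align*}
\end{theorem}

Taking $M=\Z\Gamma$, we see that $\Ext^*_{\Z\Gamma}(-,\Z\Gamma)$ interchanges the global and the local Steinberg module.

The equivariant homology $H_*^\Gamma(\mct;M)$ is the part of the homology of $\Gamma$ that is built from parabolic subgroups. If $r=1$ it is the sum of the homology groups of the cusp stabilizers. Theorem~\ref{t:main} shows that the parabolic subgroups account for all of the bad behavior of $\Gamma$.

\begin{corollary}\label{c:rel}
Suppose that $\Gamma$ has only $p$-torsion. The map $H_i^\Gamma(\mct;M)\to H_i(\Gamma;M)$ is an isomorphism for $i>d$. If $M$ is finitely generated over $\Z$, then its kernel and cokernel are finitely generated for all $i$.
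\end{corollary}

For $\SL_2$ and $|S|=1$, the corollary and the projectivity of $\St_K$ are due to Serre \cite[II.2.9]{Se2}, who suggested in \cite[\S3]{Se1} that there should be a general result of this kind. Bravo \cite{Bra} treated $\mathbf{SU}_3$, and Alvarado-Bravo \cite{AB} recently treated $\SL_2$ for arbitrary $S$. For $\GL_n$ and one place, the closest work is Quillen's analysis of unstable vector bundles \cite{Gra} and the study of the unstable complex by B\"ockle and Chinthalagiri Venkata \cite{BV}.

The duality is especially concrete when $d=r$. This happens exactly when $S$ is a single place at which the rank of $\bfg$ does not grow. Let $\Har(M)=\Hom(\St_S,M)$. This is the group of possibly infinite $d$-cycles on $X$ with coefficients in $M$, which are usually called \emph{harmonic cocycles}. An oriented apartment $\Sigma\subseteq X$ gives an element $[\Sigma]\in\Har(\Z)$. We call $\Sigma$ \emph{rational} if it belongs to a maximal $K$-split torus. Its boundary is then an apartment of $\mct$, and the classes $[\partial\Sigma]$ generate $\St_K$. We also let
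$$\chi(\Gamma)=\sum_{\sigma}(-1)^{\dim\sigma}|\Gamma_\sigma|^{-1},$$
where $\sigma$ runs over representatives of the orbits of cells in $X$.

\begin{theorem}\label{t:har}
Suppose that $d=r$, and that either $\Gamma$ has only $p$-torsion or $M$ is a $\Z_{(p)}\Gamma$-module. Then there is an isomorphism
$$\Theta:\St_K\otimes_\Gamma M\longrightarrow\Har(M)^\Gamma,\qquad [\partial\Sigma]\otimes m\longmapsto\sum_{\gamma\in\Gamma}\gamma[\Sigma]\otimes\gamma m.$$
If $\Gamma$ has only $p$-torsion and $M$ is a finite-dimensional representation over any field, then $\dim\Har(M)^\Gamma=|\chi(\Gamma)|\dim M$.
\end{theorem}

\subsection{Drinfeld modular forms}
Our main application takes place entirely in characteristic $p$. Let $S=\{\infty\}$, $A=\mco_S$ and $\bfg=\SL_n$ with $n\geq2$, so that $d=r=n-1$. Let $V=K^n$ and $V_\infty=V\otimes K_\infty$, and let $\Ci$ be the completed algebraic closure of $K_\infty$. We denote by $\Omega$ the space of injective $K_\infty$-linear maps $z:V_\infty\to\Ci$. This is the cone over Drinfeld's symmetric space, and we regard $\ell\in V_\infty$ as the function $z\mapsto z(\ell)$ on it.

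Suppose that $\Gamma\leq\SL_n(K)$ is a congruence subgroup. A \emph{Drinfeld cusp form} of rank $n$ and weight $k$ is a $\Gamma$-invariant holomorphic function on $\Omega$ that is homogeneous of degree $-k$ and vanishes at the cusps (see \cite{BBP} and Section~\ref{s:cusp}). We write $S_k(\Gamma)$ for the space of these forms. For $k\geq n$ we let $W_k=\Hom_K(\Sym^{k-n}V,\Ci)$.

\begin{theorem}\label{t:cusp}
Let $k\geq n$.
\begin{itemize}
\item[(\emph{i})] The residue map $\Res:S_k(\Gamma)\to\Har(W_k)^\Gamma$ is an isomorphism. Hence $S_k(\Gamma)\cong\St_K\otimes_\Gamma W_k$.
\item[(\emph{ii})] The space $S_k(\Gamma)$ is spanned by the series
$$\sum_{\gamma\in\Gamma}(\gamma\ell_1)^{-a_1}\cdots(\gamma\ell_n)^{-a_n},$$
where $\ell_1,\dots,\ell_n$ is a basis of $V$, $a_i\geq1$, and $\sum a_i=k$.
\item[(\emph{iii})] If $\Gamma\leq\SL_n(A)$ has only $p$-torsion, and $\zeta_A$ is the zeta function of $A$, then
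$$\dim S_k(\Gamma)=[\SL_n(A):\Gamma]\;\prod_{i=1}^{n-1}|\zeta_A(-i)|\;\binom{k-1}{n-1}.$$
\end{itemize}
\end{theorem}

The residue map commutes with $\GL_n(K)$ up to a twist by the determinant, so it respects Hecke operators. Forms of any type for congruence subgroups of $\GL_n(K)$ are covered by passing to eigenspaces.

For $n=2$, part (\emph{i}) is the theorem of Teitelbaum \cite{T}, who also proved the isomorphism between $\St_K\otimes_\Gamma W_k$ and harmonic cocycles in that case. Residues in higher rank go back to Schneider-Teitelbaum \cite{ST} in characteristic $0$. Gr\"af \cite{Gr} constructed the residue map for $n=3$ in any characteristic, and constructed a right inverse to it assuming a non-criticality statement. Dimension formulas in arbitrary rank were found for $A=\F_q[t]$ by Pink-Schieder \cite{PS} at level $t$, and by Pink \cite{P} when the level is a power of $t$. Pink expected such results to hold in general. To our knowledge Theorem~\ref{t:cusp} is new for every $n\geq3$.

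As an illustration, for the principal congruence subgroup of level $t$ in $\SL_n(\F_q[t])$, part (\emph{iii}) gives $q^{n(n-1)/2}\binom{k-1}{n-1}$, in agreement with \cite{PS}.

\subsection{Outline of proof}
As in Serre's work on trees, we divide $X$ into the cells with trivial stabilizer and the subcomplex $Y$ of the remaining cells. The chain complex of the pair $(X,Y)$ is a finite complex of finitely generated free $\Z\Gamma$-modules. Section~\ref{s:alg} explains why it suffices to compute the homology of this complex and of its dual, and Section~\ref{s:par} lists what we need about parabolic subgroups. In Section~\ref{s:coh} we show that $Y$ has no compactly supported cohomology at all, and in Section~\ref{s:top} that $Y$ has the homology of $\mct$. Theorems~\ref{t:main} and~\ref{t:har} are deduced in Section~\ref{s:proof}.

In Section~\ref{s:res} we construct the residue map and show that it is injective on bounded functions. In Section~\ref{s:cusp} we show that cusp forms are bounded. Surjectivity of the residue map, which in \cite{T} and \cite{Gr} is approached through a Poisson kernel, is then a consequence of duality.

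\section{Homological algebra}\label{s:alg}

In this section $\Gamma$ is any group. All modules are left modules, and $\otimes_\Gamma$ denotes the coinvariants of the diagonal action.

Let $C_\bullet$ be a complex of finitely generated free $\Z\Gamma$-modules in degrees $0,\dots,d$. We identify its dual $C^\bullet=\Hom_\Gamma(C_\bullet,\Z\Gamma)$ with the complex of integral cochains that have finite support on the $\Gamma$-orbit of a basis. For any $\Gamma$-module $M$ there are isomorphisms of complexes
\begin{equation}\label{e:norm}
C_\bullet\otimes_\Gamma M\cong\Hom_\Gamma(C^\bullet,M),\qquad C^\bullet\otimes_\Gamma M\cong\Hom_\Gamma(C_\bullet,M).
\end{equation}
The first sends $c\otimes m$ to $f\mapsto\sum_\gamma f(\gamma c)\gamma m$, and the second is similar. The following is the argument behind Bieri-Eckmann duality (compare \cite[VIII.10]{Bro}).

\begin{proposition}\label{p:alg}
Suppose that the homology of $C_\bullet$ is a module $E$ concentrated in degree $r$, and that the cohomology of $C^\bullet$ is a module $D$ concentrated in degree $d$. Suppose that $D$ and $E$ are nonzero and free abelian. Then $D$ and $E$ have type $FP$ and projective dimension $d-r$, and
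\begin{gather*}
H^i(\Gamma;\Hom(D,M))\cong H_{d-i}(C_\bullet\otimes_\Gamma M)\cong H_{d-r-i}(\Gamma;E\otimes M),\\
H^i(\Gamma;\Hom(E,M))\cong H^{r+i}(C^\bullet\otimes_\Gamma M)\cong H_{d-r-i}(\Gamma;D\otimes M).
\end{gather*}
\end{proposition}

\begin{proof}
Let $Z_r\leq C_r$ be the module of cycles. The sequence
$$0\to Z_r\to C_r\to\cdots\to C_0\to0$$
is exact, so it splits. Hence $Z_r$ is finitely generated and projective, and $C_\bullet$ is homotopy equivalent to $C_d\to\cdots\to C_{r+1}\to Z_r$. The latter is a projective resolution of $E$, shifted by $r$. Also, $C^0\to\cdots\to C^d$ is a free resolution of $D$. Now \eqref{e:norm} gives
$$\Ext^i_{\Z\Gamma}(D,M)\cong\Tor^{\Z\Gamma}_{d-r-i}(E,M),\qquad \Ext^i_{\Z\Gamma}(E,M)\cong\Tor^{\Z\Gamma}_{d-r-i}(D,M).$$
These are the required isomorphisms because $D$ and $E$ are free abelian. The $\Ext$ groups vanish for $i>d-r$, and they are nonzero for $i=d-r$ and $M=\Z\Gamma$. This determines the projective dimensions.
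\end{proof}

\section{Statement of results on parabolic subgroups}\label{s:par}

The facts in this section are known. The space $X$ is a locally finite CAT(0) polysimplicial complex. Since $\bfg$ is simply connected, the stabilizer of a cell fixes it pointwise. Thus the fixed set $X^F$ of a subgroup $F\leq\Gamma$ is a convex subcomplex, and it is nonempty exactly when $F$ is finite. Because $\Gamma$ is a lattice \cite{H1},
\begin{equation}\label{e:vol}
\sum_{\sigma\in\Gamma\backslash X}|\Gamma_\sigma|^{-1}<\infty .
\end{equation}

By the Solomon-Tits theorem, the reduced homology of $\mct$ is concentrated in degree $r-1$, where it is free abelian and generated by apartments. By Borel-Serre \cite[\S5]{BS2} and the K\"unneth formula, $H^*_c(X;\Z)$ is concentrated in degree $d$, where it is free abelian. Both $\St_K$ and $\St_S$ are nonzero.

Gille \cite{Gi} proved that if $[K:K^p]\leq p$ and $\bfg$ is semisimple and simply connected, then any subgroup of $\bfg(K)$ consisting of unipotent elements lies in the unipotent radical of a $K$-parabolic subgroup. Global function fields satisfy the hypothesis, so we have

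\begin{proposition}\label{p:gille}
Every nontrivial finite $p$-subgroup of $\bfg(K)$ lies in the unipotent radical of a proper $K$-parabolic subgroup.
\end{proposition}

For $\SL_n$ this is elementary linear algebra.

Let $\bfp$ be a proper $K$-parabolic subgroup with unipotent radical $\bfu$. The group $\Gamma\cap\bfu(K)$ is infinite and locally finite. For each $v\in S$, choose a point $\xi_v$ in the interior of the simplex of $\partial X_v$ that corresponds to $\bfp$. We use three facts from Bruhat-Tits theory \cite{BT}.
\begin{itemize}
\item[(P1)] The group $\bfp(K_v)$ fixes $\xi_v$.
\item[(P2)] Each element of $\bfu(K_v)$ fixes a subray of every ray that ends at $\xi_v$.
\item[(P3)] The group $\bfu(K_v)$ acts freely on the points of $\partial X_v$ opposite to $\xi_v$.
\end{itemize}
For $t\geq0$, let $\phi_t:X\to X$ move each coordinate a distance $t$ along the ray toward $\xi_v$. We call this the \emph{flow} of $\bfp$. By (P1) it commutes with $\bfp(K)$, so it preserves the fixed set of any subgroup of $\bfp(K)$.

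\begin{lemma}\label{l:flow}
If $u\in\bfu(K)$ and $B\subseteq X$ is compact, then $\phi_t(B)\subseteq X^u$ for $t\gg0$.
\end{lemma}

\begin{proof}
We may assume that $B$ is a cell. It lies in a product of apartments whose boundaries contain the points $\xi_v$, and there $\phi_t$ is a translation. Since $X^u$ is convex, it suffices to apply (P2) to the vertices of $B$.
\end{proof}

\section{Cohomology of the singular set}\label{s:coh}

In this section and the next, $\Gamma$ has only $p$-torsion. The \emph{singular set} of $\Gamma$ is the subcomplex
$$Y=\bigcup_{1\neq\gamma\in\Gamma}X^\gamma .$$
The group $\Gamma$ acts freely on the cells that are not in $Y$, and by \eqref{e:vol} there are only finitely many orbits of such cells.

Horoballs in a product of trees have no compactly supported cohomology, as was shown in \cite[\S6]{SW}. We begin by proving the same for fixed sets.

\begin{lemma}\label{l:fixed}
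If $F\leq\Gamma$ is a nontrivial finite subgroup, then $H^*_c(X^F;\Z)=0$.
\end{lemma}

\begin{proof}
Use Proposition~\ref{p:gille} to choose $\bfp$ with $F\leq\bfu(K)$, and let $\phi_t$ be its flow. We claim that the map
$$X^F\times[0,\infty)\to X^F,\qquad(x,t)\mapsto\phi_t(x)$$
is proper.

If not, there is a sequence $(x_i,t_i)$ that leaves every compact set while $\phi_{t_i}(x_i)$ stays bounded. Since $\phi_t$ moves points a distance proportional to $t$, we have $t_i\to\infty$. Fix $v\in S$ and project the paths $s\mapsto\phi_{t_i+s}(x_i)$, $s\geq-t_i$, to $X_v$. The projections are geodesic rays that end at $\xi_v$ and are fixed by $F$. A subsequence converges to a geodesic line that ends at $\xi_v$ and is fixed by $F$. The other end of this line is opposite to $\xi_v$, which contradicts (P3).

By the claim, the identity map of $X^F$ factors through $X^F\times[0,\infty)$ by proper maps. The latter space has trivial compactly supported cohomology.
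\end{proof}

\begin{proposition}\label{p:coh}
We have $H^*_c(Y;\Z)=0$. Hence $H^*_c(X,Y;\Z)\to H^*_c(X;\Z)$ is an isomorphism.
\end{proposition}

\begin{proof}
Order the nontrivial elements of $\Gamma$, and consider the \v Cech complex
$$0\to C^*_c(Y)\to\bigoplus_{\gamma_0}C^*_c(X^{\gamma_0})\to\bigoplus_{\gamma_0<\gamma_1}C^*_c(X^{\gamma_0}\cap X^{\gamma_1})\to\cdots$$
In each cochain degree this is a direct sum over cells $\sigma$ of $Y$. The summand for $\sigma$ is the augmented cochain complex of the simplex on the finite nonempty set $\Gamma_\sigma-\{1\}$. So the sequence is exact.

Each intersection $X^{\gamma_0}\cap\cdots\cap X^{\gamma_j}$ is either empty or the fixed set of a nontrivial finite group. By Lemma~\ref{l:fixed}, every term after $C^*_c(Y)$ is an acyclic complex. The spectral sequence of this first quadrant double complex shows that $C^*_c(Y)$ is acyclic too.
\end{proof}

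\section{Topology of the singular set}\label{s:top}

\subsection{Comparison with the Tits building}
The arguments in this subsection are modeled on those of Brown \cite[IX.11]{Bro} and Quillen \cite{Q} for posets of $p$-subgroups.

\begin{lemma}\label{l:tits}
If $F\leq\Gamma$ is a nontrivial finite subgroup, then $\mct^F$ is contractible.
\end{lemma}

\begin{proof}
Choose $\bfp$ with $F\leq\bfu(K)$, and let $b\in\mct^F$ be the barycenter of the simplex of $\bfp$. A parabolic subgroup opposite to $\bfp$ meets $\bfu$ trivially, so no point of $\mct^F$ is opposite to $b$. Thus each point of $\mct^F$ is joined to $b$ by a unique geodesic, which is fixed by $F$. Contract along these geodesics.
\end{proof}

Let $Z$ be the singular set of the diagonal action of $\Gamma$ on $\mct\times X$. That is,
$$Z=\bigcup_{1\neq\gamma\in\Gamma}\mct^\gamma\times X^\gamma .$$

\begin{lemma}\label{l:Z}
The projections $Z\to Y$ and $Z\to\mct$ induce isomorphisms on homology.
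\end{lemma}

\begin{proof}
For both maps, the preimage of an open cell is the product of that cell with a subcomplex of the other factor. By filtering by the dimension of the cells in the base, we see that it suffices to show that these subcomplexes are acyclic.

Over a cell $\sigma$ of $Y$, the subcomplex is the finite union of the sets $\mct^\gamma$ with $1\neq\gamma\in\Gamma_\sigma$. All intersections of these sets are contractible by Lemma~\ref{l:tits}, so the union is acyclic by Mayer-Vietoris.

Over the simplex of a parabolic subgroup $\bfp$, the subcomplex is the union of the sets $X^\gamma$ with $1\neq\gamma\in\Gamma\cap\bfp(K)$. This union is preserved by the flow of $\bfp$. Choose a nontrivial $u\in\Gamma\cap\bfu(K)$. By Lemma~\ref{l:flow}, the flow carries any compact subset of the union into $X^u$. Since $X^u$ is nonempty, convex and contained in the union, the union is acyclic.
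\end{proof}

The projections are $\Gamma$-equivariant and $X$ is contractible, so we have

\begin{proposition}\label{p:top}
The homology $H_*(X,Y;\Z)$ is concentrated in degree $r$, and $H_r(X,Y;\Z)\cong\St_K$ as $\Gamma$-modules.
\end{proposition}

\subsection{Rational apartments}
When $d=r$ we need to know this isomorphism explicitly.

\begin{lemma}\label{l:apt}
Suppose that $d=r$, and let $\Sigma\subseteq X$ be an oriented rational apartment. For any $N$, all but finitely many cells $\sigma$ of $\Sigma$ have $|\Gamma_\sigma|\geq N$. The isomorphism of Proposition~\ref{p:top} sends $[\partial\Sigma]$ to the finite chain obtained from $[\Sigma]$ by deleting the chambers that lie in $Y$.
\end{lemma}

\begin{proof}
Choose an origin in $\Sigma$, and identify $\partial\Sigma\subseteq\mct$ with the unit sphere. For each vertex $\omega$ of $\partial\Sigma$, choose a finite subgroup $F_\omega\leq\Gamma$ of order at least $\max(N,2)$ in the unipotent radical of the corresponding parabolic subgroup. By (P2) there is some $s_0$ such that $F_\omega$ fixes $s\omega$ for all $\omega$ and all $s\geq s_0$.

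Any $\eta\in\partial\Sigma$ is a positive combination $\sum c_\omega\omega$ of the vertices of the open simplex that contains it. There are at most $r$ terms, so $c_\omega\geq1/r$ for some $\omega$. For this $\omega$, the group $F_\omega$ lies in the parabolic subgroup of the simplex. Hence it fixes $\eta$, and its fixed set in $\Sigma$ is preserved by translation toward each vertex of the simplex. It follows that $F_\omega$ fixes $t\eta$ for all $t\geq rs_0$.

This proves the first claim. It also shows that for $t\geq rs_0$, the map $\eta\mapsto(\eta,t\eta)$ lifts $\partial\Sigma$ to $Z$. Thus $[\partial\Sigma]$ corresponds to the sphere of radius $t$ in $\Sigma$, viewed as a cycle in $Y$. This sphere bounds a ball in $\Sigma$ whose complement lies in $Y$, and the second claim follows.
\end{proof}

\section{Duality}\label{s:proof}

Suppose that $\Gamma$ has only $p$-torsion, and let $C_\bullet$ be the cellular chain complex of the pair $(X,Y)$. It consists of finitely generated free $\Z\Gamma$-modules, and its dual is $C^\bullet=C^*_c(X,Y;\Z)$.

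\begin{proof}[Proof of Theorem~\ref{t:main}]
By Propositions~\ref{p:coh} and~\ref{p:top}, we may apply Proposition~\ref{p:alg} with $D=\St_S$ and $E=\St_K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:rel}]
The augmented chain complex of $\mct$ gives an exact sequence
\begin{multline*}
H_{i-r+1}(\Gamma;\St_K\otimes M)\to H_i^\Gamma(\mct;M)\\ \to H_i(\Gamma;M)\to H_{i-r}(\Gamma;\St_K\otimes M).
\end{multline*}
The outer terms are $H_{i+1}$ and $H_i$ of the complex $C_\bullet\otimes_\Gamma M$. This complex vanishes above degree $d$, and its terms are finite sums of copies of $M$.
\end{proof}

\begin{lemma}\label{l:euler}
We have $\sum_i(-1)^i\rank_{\Z\Gamma}C_i=\chi(\Gamma)$.
\end{lemma}

\begin{proof}
Denote the left side by $\rho(\Gamma)$. If $\Gamma'\leq\Gamma$ has finite index, then $H_*(\Gamma';\St_K)$ can be computed either from the complex for $\Gamma'$ or from the restriction of the complex for $\Gamma$. Comparing Euler characteristics gives $\rho(\Gamma')=[\Gamma:\Gamma']\rho(\Gamma)$. If $\Gamma'$ is normal, counting its free orbits of cells gives
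$$\rho(\Gamma)=\frac{\rho(\Gamma')}{[\Gamma:\Gamma']}=\sum_{\substack{\sigma\in\Gamma\backslash X\\ \Gamma_\sigma\cap\Gamma'=1}}(-1)^{\dim\sigma}|\Gamma_\sigma|^{-1}.$$
Let $\Gamma'$ run through a descending sequence of congruence subgroups with trivial intersection. By \eqref{e:vol}, the right side converges to $\chi(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:har}]
The sum that defines $\Theta$ has finitely many nonzero terms on each chamber. Indeed, by Lemma~\ref{l:apt} the apartment $\Sigma$ contains only finitely many chambers from any one $\Gamma$-orbit.

First suppose that $\Gamma$ has only $p$-torsion. By Proposition~\ref{p:coh}, restriction to the chambers outside $Y$ is an isomorphism
$$\Har(M)^\Gamma\longrightarrow\Hom_\Gamma(H^d_c(X,Y;\Z),M).$$
By \eqref{e:norm}, summation over $\Gamma$ identifies $H_d(C_\bullet\otimes_\Gamma M)=\St_K\otimes_\Gamma M$ with the group on the right. By Lemma~\ref{l:apt}, it sends $[\partial\Sigma]\otimes m$ to the restriction of $\sum\gamma[\Sigma]\otimes\gamma m$. So $\Theta$ is well defined and is an isomorphism. If $M$ is a finite-dimensional representation, then $C_\bullet\otimes_\Gamma M$ has homology only in degree $d$, and Lemma~\ref{l:euler} gives its dimension.

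Now let $\Gamma$ be arbitrary, and let $M$ be a $\Z_{(p)}\Gamma$-module. Choose a normal subgroup of finite index with only $p$-torsion, and let $\Gamma_1\leq\Gamma$ be the preimage of a Sylow $p$-subgroup of the quotient. Then $\Gamma_1$ has only $p$-torsion, and its index is prime to $p$. Let $\Theta_1$ be the isomorphism for $\Gamma_1$.

The composite of $\Theta_1$ with the trace $\Har(M)^{\Gamma_1}\to\Har(M)^\Gamma$ is given by the formula for $\Theta$. So $\Theta$ is well defined, and it is surjective because the trace is. The composite of the transfer $\St_K\otimes_\Gamma M\to\St_K\otimes_{\Gamma_1}M$ with $\Theta_1$ is also given by the formula for $\Theta$. The transfer is injective, so $\Theta$ is injective.
\end{proof}

\section{Residues}\label{s:res}

For the rest of the paper we use the notation of Section 1.4. Let $\mco_\infty$ be the valuation ring of $K_\infty$, with uniformizer $\pi$ and residue field $\F_q$, and normalize so that $|\pi|=q^{-1}$.

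\subsection{Functions on $\Omega$}
We identify $X$ with the space of homothety classes of norms on $V_\infty$. An ordered basis $\ell=(\ell_1,\dots,\ell_n)$ determines the apartment $\Sigma_\ell$ of norms $\nu$ for which $\ell$ is orthogonal. We orient it by the coordinates $(\log\nu(\ell_i))_i\in\R^n/\R(1,\dots,1)$. Permuting the basis changes the orientation by the sign of the permutation.

Each $z\in\Omega$ defines a norm $\nu_z(\ell)=|z(\ell)|$. The polyannulus
$$U_\ell=\{\,z\mid |\pi z(\ell_n)|<|z(\ell_1)|<\cdots<|z(\ell_n)|\,\}$$
is the preimage of an open chamber $\sigma_\ell$ of $\Sigma_\ell$. We orient $\sigma_\ell$ like $\Sigma_\ell$. Every chamber of $X$ arises in this way.

Let $\mch_k$ be the space of holomorphic functions on $\Omega$ that are homogeneous of degree $-k$, with the action $(gf)(z)=f(z\circ g)$ of $\GL_n(K_\infty)$. On $U_\ell$, any $f\in\mch_k$ has a Laurent expansion
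$$f=\sum_{a_1+\cdots+a_n=k}c_a\,\ell^{-a},\qquad \ell^{-a}=\ell_1^{-a_1}\cdots\ell_n^{-a_n}.$$

We recall some standard facts (see \cite[\S6]{D}, \cite[\S1]{SS} and \cite{FvdP}). The space $\Omega$ is smooth and connected. For a fixed norm $\nu_0$ it is exhausted by the affinoids $\{q^{-j}\nu_0\leq\nu_z\leq q^j\nu_0\}$, and $\mch_k$ has the topology of uniform convergence on them. Each coefficient $c_a$ is a continuous function of $f$. The quotients of polynomials by products of nonzero elements of $V_\infty$ are dense in $\mch_k$. By partial fractions, these quotients are spanned by the Laurent monomials $m^{-b}$, where $m$ runs over the bases of $V_\infty$.

Finally, let $0\neq\sum g_j\ell_j\in V_\infty$. Among the indices for which $|g_j|$ is maximal, take the largest. The corresponding term $g_j\ell_j$ is strictly larger than all of the others throughout $U_\ell$. We call it the \emph{dominant term}.

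\subsection{The residue map}
For $h\in\mch_n$, let $\res_\ell(h)=c_{\mathbf 1}/\det(\ell)$, where $\mathbf 1=(1,\dots,1)$ and $c_{\mathbf 1}$ is the coefficient in the expansion of $h$ on $U_\ell$. The next proposition is well known in characteristic $0$ \cite{ST}. We include a proof that works in characteristic $p$.

\begin{proposition}\label{p:res}
For $h\in\mch_n$ there is a cycle $\res(h)\in\Har(\Ci)$ whose coefficient on $\sigma_\ell$ is $\res_\ell(h)$, for every basis $\ell$. If $m$ is a basis of $V_\infty$, then
$$\res(m^{-\mathbf 1})=\det(m)^{-1}[\Sigma_m],\qquad \res(m^{-b})=0\ \text{ for }b\neq\mathbf 1.$$
\end{proposition}

\begin{proof}
We show that $\res_\ell(m^{-b})$ is the coefficient of $\sigma_\ell$ in the cycle given in the statement. This suffices. Independence of $\ell$ and the cycle condition are linear relations, each among finitely many of the continuous functionals $\res_\ell$, so they pass from monomials to all of $\mch_n$.

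Suppose that $b_i\neq1$ for some $i$. The series $\sum_j\binom{j-b_i}{j}t^j=(1-t)^{b_i-1}$ is not constant in $\F_p[[t]]$, so $\binom{j-b_i}{j}\neq0$ in $\F_p$ for some $j>0$. Hence $m^{-b}$ is a multiple of the $j$th divided power derivative of $m_i^jm^{-b}$ with respect to $m_i$. In the coordinates $\ell$, this operator is a linear combination, with constant coefficients, of divided power derivatives $\partial^{[\alpha]}$ with $|\alpha|=j$. The monomial $\ell^{-\mathbf 1}$ does not occur in $\partial^{[\alpha]}$ of any Laurent series, because $\prod_s\binom{\alpha_s-1}{\alpha_s}=0$ for $\alpha\neq0$. Thus $\res_\ell(m^{-b})=0$.

Now let $b=\mathbf 1$. Write $m_i=\sum_jg_{ij}\ell_j$, and let $j(i)$ be the index of the dominant term, so that $m_i=g_{ij(i)}\ell_{j(i)}(1+\epsilon_i)$ with $|\epsilon_i|<1$ on $U_\ell$. Then $\det(m)\res_\ell(m^{-\mathbf 1})$ is the constant term of
$$\frac{d\log m_1\wedge\cdots\wedge d\log m_n}{d\log\ell_1\wedge\cdots\wedge d\log\ell_n}.$$
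Expanding the $(1+\epsilon_i)^{-1}$ as geometric series expresses this constant term as a power series with integer coefficients in the ratios $g_{ij}/g_{ij(i)}$. We may compute that power series formally over $\Q$. There the forms $d\log(1+\epsilon_i)$ are exact and contribute nothing. So the constant term is the sign of $i\mapsto j(i)$ if this map is a permutation, and is $0$ otherwise.

The norms in $\sigma_\ell$ take $n$ distinct classes of values modulo $q^\Z$. A basis is orthogonal for such a norm exactly when its vectors represent all $n$ classes. Hence $i\mapsto j(i)$ is a permutation exactly when $\sigma_\ell\subseteq\Sigma_m$. In that case $\log\nu(m_i)-\log\nu(\ell_{j(i)})$ is constant on $\sigma_\ell$, so the sign compares the two orientations.
\end{proof}

For $k\geq n$ we define
$$\Res:\mch_k\to\Har(W_k),\qquad \Res(f)(P)=\res(Pf)\quad\text{for }P\in\Sym^{k-n}V.$$
By Proposition~\ref{p:res}, $\Res(gf)=\det(g)^{-1}g\Res(f)$ for $g\in\GL_n(K)$. Moreover, if $\ell$ is a basis of $V$ and all $a_i\geq1$, then
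\begin{equation}\label{e:mono}
\Res(\ell^{-a})=\det(\ell)^{-1}[\Sigma_\ell]\otimes w_{\ell,a},
\end{equation}
where $w_{\ell,a}(P)$ is the coefficient of $\ell^{a-\mathbf 1}$ in $P$. For fixed $\ell$, the $w_{\ell,a}$ form a basis of $W_k$.

\subsection{Bounded functions}
For an $\mco_\infty$-lattice $\Lambda\subseteq V_\infty$, let $\Omega_\Lambda$ be the affinoid of all $z$ such that $|z(\ell)|=1$ for every $\ell\in\Lambda-\pi\Lambda$. Let $|f|_\Lambda$ be the supremum of $|f|$ on $\Omega_\Lambda$. The reduction of $\Omega_\Lambda$ is the affine space over $\overline\F_q$ with coordinates $\overline\Lambda=\Lambda/\pi\Lambda$, with the $\F_q$-rational hyperplanes removed. So any $f\in\mch_k$ with $|f|_\Lambda\leq1$ reduces to a rational function $\bar f$ of degree $-k$ with poles only along those hyperplanes, and $\bar f\neq0$ if $|f|_\Lambda=1$.

\begin{lemma}\label{l:red}
Let $\ell$ be a basis of $\Lambda$, and suppose $|f|_\Lambda\leq1$. Then the Laurent coefficients of $f$ on $U_\ell$ satisfy $|c_a|\leq1$. Their reductions are the coefficients of the iterated Laurent series obtained by expanding $\bar f$ first in $\bar\ell_1$, then in $\bar\ell_2$, and so on.
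\end{lemma}

\begin{proof}
By density and the continuity of each $c_a$, we may assume that $f$ is a polynomial divided by a product of elements $m\in\Lambda-\pi\Lambda$. These elements have absolute value $1$ on $\Omega_\Lambda$, so the polynomial has integral coefficients in the coordinates $\ell$.

The dominant term of $m=\sum g_j\ell_j$ is the last one whose coefficient is a unit. Expand $1/m$ as a geometric series about this term. The result has integral coefficients, and it reduces to the geometric series for $1/\bar m$ about the last nonzero term of $\bar m$. That series is the iterated expansion of $1/\bar m$. Multiplying these expansions proves the lemma.
\end{proof}

Let $|\det\Lambda|$ be the absolute value of the determinant of a basis of $\Lambda$. We say that $f\in\mch_k$ is \emph{bounded} if
$$\|f\|=\sup_\Lambda|f|_\Lambda\,|\det\Lambda|^{-k/n}<\infty .$$
The last part of the next proof is in the spirit of the iterated residues of Jeffrey-Kirwan and Brion-Vergne \cite{BrV}.

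\begin{proposition}\label{p:inj}
Let $k\geq n$. If $f\in\mch_k$ is bounded and nonzero, then $\Res(f)\neq0$.
\end{proposition}

\begin{proof}
Since $\Omega$ is connected, $\|f\|>0$. Choose $\Lambda$ with $|f|_\Lambda|\det\Lambda|^{-k/n}>q^{-1/n}\|f\|$, and scale $f$ so that $|f|_\Lambda=1$. We claim that for every basis $\ell$ of $\Lambda$ and every $0\leq j<n$,
\begin{equation}\label{e:pole}
|c_a|=1\quad\Longrightarrow\quad a_1+\cdots+a_j<k.
\end{equation}
Let $\Lambda_j$ be the lattice with ordered basis
$$(\ell_{j+1},\dots,\ell_n,\pi^{-1}\ell_1,\dots,\pi^{-1}\ell_j).$$
This basis defines the same polyannulus $U_\ell$. In it, the coefficient $c_a$ becomes $\pi^{-(a_1+\cdots+a_j)}c_a$. Applying Lemma~\ref{l:red} to $\Lambda_j$ and a multiple of $f$, and using $|\det\Lambda_j|=q^j|\det\Lambda|$, we obtain
$$q^{a_1+\cdots+a_j}|c_a|\leq|f|_{\Lambda_j}\leq\|f\|\,q^{jk/n}|\det\Lambda|^{k/n}<q^{(jk+1)/n}\leq q^k .$$
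This proves \eqref{e:pole}.

Now choose a basis $\bar\ell$ of $\overline\Lambda$, and $j\geq0$ as large as possible, with the following property: when $\bar f$ is expanded successively in $\bar\ell_1,\dots,\bar\ell_j$, some monomial $\bar\ell_1^{-a_1}\cdots\bar\ell_j^{-a_j}$ with $a_1,\dots,a_j\geq1$ has a nonzero coefficient $g$. The choice $j=0$, $g=\bar f$ is allowed. Lift $\bar\ell$ to a basis $\ell$ of $\Lambda$.

Suppose that $j<n$. The coefficient $g$ is a rational function of $\bar\ell_{j+1},\dots,\bar\ell_n$, homogeneous of degree $a_1+\cdots+a_j-k$, with poles only along $\F_q$-rational hyperplanes. If it had a pole, we could change the basis of the span of $\bar\ell_{j+1},\dots,\bar\ell_n$ so that the pole lies along $\bar\ell_{j+1}=0$. This does not affect the first $j$ expansions, and it would allow us to increase $j$. So $g$ is a nonzero polynomial, and therefore $a_1+\cdots+a_j\geq k$. By Lemma~\ref{l:red}, any monomial of $g$ now contradicts \eqref{e:pole}.

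Hence $j=n$, and $c_a\neq0$ for some $a$ with all $a_i\geq1$. Then $\res_\ell(\ell^{a-\mathbf 1}f)\neq0$. The polynomial $\ell^{a-\mathbf 1}$ lies in $\Sym^{k-n}V\otimes K_\infty$, so $\Res(f)\neq0$.
\end{proof}

\section{Cusp forms}\label{s:cusp}

For a nonzero $K$-linear form $\eta$ on $V$, extended to $V_\infty$, let
$$\delta_\eta(z)=\min\{\,|z(\ell)|\mid\ell\in V_\infty,\ \eta(\ell)=1\,\}.$$
A function $f\in\mch_k^\Gamma$ is a \emph{cusp form} if, for every $\eta$, we have $f(z)\to0$ as $\delta_\eta(z)\to\infty$ with the restriction of $z$ to $\ker\eta$ held fixed. This says that only positive powers occur in the expansion of $f$ at each cusp, which is the definition in \cite[\S\S5--6]{BBP}.

\subsection{Cusp forms are bounded}
Let $L=A^n\subseteq V$. Fix $a\in A$ with $|a|>1$ such that $\Gamma$ contains the principal congruence subgroup of level $a$. For $z\in\Omega$ define
$$\mu(z)=\min_{0\neq\ell\in L}|z(\ell)|,\qquad \Delta(z)=\frac{|z(\ell_1)\cdots z(\ell_n)|}{|\det(\ell_1,\dots,\ell_n)|},$$
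where $\ell_1,\dots,\ell_n$ is any basis of $V_\infty$ that is orthogonal for $\nu_z$. The ratio $\Delta(z)/\delta_\eta(z)$ depends only on $\eta$ and the restriction of $z$ to $\ker\eta$.

We use two facts from reduction theory \cite{H1}. First, since $1/\delta_\eta(z)$ is the norm of $\eta$ dual to $\nu_z$, Minkowski's theorem gives a constant $c>0$ such that for every $z$,
\begin{equation}\label{e:mink}
\delta_\eta(z)\geq c\,\Delta(z)^{1/n}\quad\text{for some nonzero }\eta\in\Hom_A(L,A).
\end{equation}
Second, by Mahler's criterion, each set $\{\mu\geq1,\ \Delta\leq\Delta_0\}$ lies in the $\Gamma$-orbit of an affinoid. So every $f\in\mch_k^\Gamma$ is bounded on it.

\begin{lemma}\label{l:max}
Let $f\in S_k(\Gamma)$ and $0\neq\eta\in\Hom_A(L,A)$. Suppose that $\mu(z)\geq1$ and $\delta=\delta_\eta(z)>1$, and let $H=z(aL\cap\ker\eta)$. Then there is some $z'\in\Omega$ with $\mu(z')\geq1$, $\Delta(z')=\Delta(z)/\delta$, and
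$$|f(z)|\leq|f(z')|\prod_{0\neq h\in H}\min(1,|h|/\delta).$$
\end{lemma}

\begin{proof}
Let $E=z(\ker\eta)$ be the $K_\infty$-span of $H$. Then $H$ is discrete and cocompact in $E$, and its nonzero elements have absolute value greater than $1$. Choose $\ell_0$ with $\eta(\ell_0)=1$. For $t\in\Ci-E$, let $z_t$ agree with $z$ on $\ker\eta$ and send $\ell_0$ to $t$. Then $\delta_\eta(z_t)=\dist(t,E)$.

If $\dist(t,E)\geq1$, then $\mu(z_t)\geq1$. Indeed, $z_t$ agrees with $z$ on $L\cap\ker\eta$, and any other $\ell\in L$ has $|z_t(\ell)|\geq|\eta(\ell)|\geq1$. So we may take $z'=z_t$ for any $t$ with $\dist(t,E)=1$ that satisfies the last inequality of the lemma.

For $m\in aL\cap\ker\eta$, the transvection $\ell\mapsto\ell+\eta(\ell)m$ lies in $\Gamma$. Hence $t\mapsto f(z_t)$ is $H$-periodic. The additive entire function
$$e(t)=t\prod_{0\neq h\in H}(1-t/h)$$
is the rigid analytic quotient map of $\Ci$ by $H$, and it maps each closed unit disc isometrically onto a closed unit disc. The set $\{\dist(t,E)<1\}$ consists of finitely many $H$-orbits of open unit discs, with centers $b_1,\dots,b_s\in E$. So on its complement we have $f(z_t)=g(e(t))$, where $g$ is holomorphic outside the open unit discs about the points $e(b_i)$.

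Because $f$ is a cusp form, $g$ tends to $0$ at infinity. Thus $g$ is holomorphic on an affinoid in the projective line and vanishes at $\infty$. Its Mittag-Leffler decomposition \cite[\S2.2]{FvdP} has the form
$$g(y)=\sum_i\sum_{j\geq1}g_{ij}\,(y-e(b_i))^{-j},\qquad\max|g_{ij}|=\max|g| .$$
It follows that
\begin{equation}\label{e:ml}
|g(y)|\leq\frac{\max|g|}{\min_i|y-e(b_i)|}.
\end{equation}
In particular, $|g|$ attains its maximum at a point at distance exactly $1$ from some $e(b_i)$. This point is $e(t')$ for some $t'$ with $\dist(t',E)=1$, and we let $z'=z_{t'}$.

It remains to estimate the denominator in \eqref{e:ml} at $y=e(z(\ell_0))$. Let $w$ be an element of least absolute value in the coset $z(\ell_0)-b_i+H$. Then $|w|\geq\delta$, and $|w-h|=\max(|w|,|h|)$ for all $h\in H$. Therefore
$$|y-e(b_i)|=|e(w)|=|w|\prod_{0\neq h\in H}\frac{|w-h|}{|h|}\geq\prod_{0\neq h\in H}\max(1,\delta/|h|).\qedhere$$
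\end{proof}

\begin{proposition}\label{p:bdd}
Every $f\in S_k(\Gamma)$ with $k\geq1$ is bounded.
\end{proposition}

\begin{proof}
On $\Omega_\Lambda$ we have $\Delta=|\det\Lambda|^{-1}$, so it suffices to bound $|f|\Delta^{k/n}$ on $\Omega$. This function is invariant under scaling, so we need only bound it where $\mu=1$.

Let $\Delta_0=(2/c)^n$, and let $B$ bound $|f|$ on $\{\mu\geq1,\ \Delta\leq\Delta_0\}$. If $\mu(z)\geq1$ and $\Delta(z)>\Delta_0$, then \eqref{e:mink} and Lemma~\ref{l:max} give some $z'$ with $\mu(z')\geq1$, $\Delta(z')\leq\Delta(z)/2$ and $|f(z)|\leq|f(z')|$. By iterating, we see that $|f|\leq B$ on all of $\{\mu\geq1\}$.

Now suppose that $\mu(z)=1$ and $\Delta(z)>\Delta_0$. Choose $\eta$ as in \eqref{e:mink}, and choose $\ell\in L$ with $|z(\ell)|=1$. Since $\delta_\eta(z)>1$, we must have $\eta(\ell)=0$. Thus $H$ contains the $k$ distinct elements $az(\ell),\dots,a^kz(\ell)$, each of absolute value at most $|a|^k$. Lemma~\ref{l:max} gives
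$$|f(z)|\leq B\,|a|^{k^2}\delta_\eta(z)^{-k}\leq B\,|a|^{k^2}c^{-k}\Delta(z)^{-k/n}.$$
If instead $\Delta(z)\leq\Delta_0$, then $|f(z)|\Delta(z)^{k/n}\leq B\Delta_0^{k/n}$.
\end{proof}

\subsection{Poincar\'e series}
Let $\ell$ be a basis of $V$, and let $b_1,\dots,b_n\geq1$ have sum $k$. Define
$$E_{\ell,b}=\sum_{\gamma\in\Gamma}(\gamma\ell)^{-b}.$$

\begin{lemma}\label{l:poinc}
The series $E_{\ell,b}$ converges in $\mch_k$ to a cusp form, and
$$\Res(E_{\ell,b})=\det(\ell)^{-1}\,\Theta([\partial\Sigma_\ell]\otimes w_{\ell,b}).$$
\end{lemma}

\begin{proof}
The vectors $\gamma\ell_i$ all lie in a single $A$-lattice $L'\subseteq V$, which is discrete in $V_\infty$. On each affinoid of $\Omega$, the numbers $|z(\gamma\ell_i)|$ are therefore bounded away from $0$, and $\max_i|z(\gamma\ell_i)|\to\infty$ uniformly as $\gamma$ leaves finite subsets of $\Gamma$. Since all $b_i\geq1$, the terms of the series tend to $0$, and the series converges to an element of $\mch_k^\Gamma$.

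Fix $\eta$ and the restriction of $z$ to $\ker\eta$. There is some $\epsilon>0$ such that every nonzero $m\in L'$ has $|z(m)|\geq\epsilon$ if $\eta(m)=0$, and $|z(m)|\geq\epsilon\,\delta_\eta(z)$ otherwise. For each $\gamma$, at least one $\gamma\ell_i$ lies outside $\ker\eta$. So $|E_{\ell,b}(z)|\leq\epsilon^{-k}/\delta_\eta(z)$ when $\delta_\eta(z)\geq1$, and $E_{\ell,b}$ is a cusp form.

The formula for the residue follows from \eqref{e:mono}, since $\Res$ is $\Gamma$-equivariant and is continuous on each chamber.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cusp}]
The map $\Res:S_k(\Gamma)\to\Har(W_k)^\Gamma$ is injective by Propositions~\ref{p:inj} and~\ref{p:bdd}.

The module $W_k$ has characteristic $p$, so Theorem~\ref{t:har} applies to it whatever the torsion in $\Gamma$. The elements $[\partial\Sigma_\ell]\otimes w_{\ell,b}$ span $\St_K\otimes_\Gamma W_k$. By Lemma~\ref{l:poinc} and the surjectivity of $\Theta$, the residues of the series $E_{\ell,b}$ span $\Har(W_k)^\Gamma$. This proves (\emph{i}) and (\emph{ii}).

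If $\Gamma$ has only $p$-torsion, then Theorem~\ref{t:har} gives
$$\dim S_k(\Gamma)=|\chi(\Gamma)|\dim W_k=|\chi(\Gamma)|\binom{k-1}{n-1}.$$
The number $\chi(\Gamma)$ is the covolume of $\Gamma$ for the Euler-Poincar\'e measure \cite[\S3]{Se1}. It is multiplicative in the index, and the volume formula for $\SL_n$ (see \cite{Se1,H2}) states that $\chi(\SL_n(A))=\prod_{i=1}^{n-1}\zeta_A(-i)$. This proves (\emph{iii}).
\end{proof}

\end{document}
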